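\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newenvironment{proof}[1][]{\par\medbreak\noindent{\bfseries Proof#1. }}{\hfill$\Box$\medbreak}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\fe}{f^\varepsilon}
\newcommand{\tfe}{\tilde f^\varepsilon}
\newcommand{\fin}{f^{\mathrm{in}}}
\newcommand{\nin}{n^{\mathrm{in}}}
\newcommand{\fa}{f_{\mathrm a}}
\newcommand{\jv}[1]{\langle #1\rangle}
\newcommand{\pv}{{}^\perp v}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\D}{\mathrm D}
\newcommand{\cc}{\mathsf c}
\newcommand{\sn}{\mathsf s}
\newcommand{\one}{\mathbf 1}
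\newcommand{\tQ}{\widetilde Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}

\begin{document}

\title{Strong magnetic fields and global smooth solutions of the three dimensional Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Global regularity for large data is a central open question for the Boltzmann equation in three space dimensions. We consider hard spheres on the torus, in a uniform magnetic field of strength $1/\eps$. When the particles also collide with a Maxwellian background, however dilute, we prove that every smooth nonnegative initial density generates a global smooth solution once the field is strong enough. This solution relaxes along the magnetic lines, and then diffuses across them on the time scale $\eps^{-2}$. Without background, the lifespan tends to infinity with the field for all smooth data. It is infinite for arbitrarily large data whose mass, momentum and energy vary little from one magnetic line to another. The relaxation time is then of order $\eps^{-4}$, as predicted in the 1950s for collisions between like particles.
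\end{abstract}

\section{Introduction}

The purpose of this paper is to show that a strong magnetic field can prevent singularities in the nonlinear Boltzmann equation. We treat three dimensional data of arbitrary size, and we follow the solutions until they reach equilibrium.

Let $\fe(t,x,v)$ be the density of a population of charged particles, with position $x=(\bar x,z)\in\T^2\times\T$, $\T=\R/\mathbb Z$, and velocity $v\in\R^3$. Under the magnetic field $e_3/\eps$ it satisfies
\begin{equation}\label{Bol}
\partial_t\fe+v\cdot\nabla_x\fe+\frac{\pv}{\eps}\cdot\nabla_v\fe=\cC(\fe):=Q(\fe,\fe)+\beta\,Q(\fe,\mu),\qquad \fe(0)=\fin .
\end{equation}
Here $\pv=(v_2,-v_1,0)$, $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$, and $\beta\ge0$ is fixed. The operator $Q$ is that of hard spheres,
\[
Q(f,F)=Q^+(f,F)-\nu[F]f,\qquad \nu[F](v)=\int_{\R^3}|v-v_*|F(v_*)\dd v_*,
\]
\[
Q^+(f,F)(v)=\int_{\R^3}\!\int_{S^2}|v-v_*|f(v')F(v'_*)\dd\sigma\dd v_*,\qquad v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma,
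\]
where $\dd\sigma$ is the uniform probability measure. The term $\beta Q(\fe,\mu)$ describes collisions with a neutral background of density $\beta$. It is a linear Boltzmann operator of the kind analyzed by Bostan and Gamba \cite{BG}, who determined the effect of a strong field on such operators in two dimensions. The quadratic term, absent from \cite{BG}, describes collisions between the charged particles themselves. With this term it is not known in general whether smooth solutions exist for all times. The background gives no direct help, since $\beta$ scales to zero when one zooms in on a possible singularity.

Formally, three time scales follow the fast gyration. The operator $\cC$ commutes with rotations, and the perpendicular velocity has zero mean over a cyclotronic period. For times of order one we therefore expect the \emph{parallel model}
\begin{equation}\label{Par}
\partial_tf+v_3\partial_zf=\cC(f),\qquad f(0)=\fin,
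\end{equation}
in which $\bar x$ is only a parameter. It brings each magnetic line to its own equilibrium. Next, every collision with the background moves the guiding center $x+\eps\,\pv$ by a distance of order $\eps$. This produces a diffusion across the lines for $t\sim\eps^{-2}$. A collision between two like particles, on the other hand, preserves the sum of their guiding centers. When $\beta=0$ the density should thus move only for $t\sim\eps^{-4}$, as found by Simon \cite{Sim} and by Longmire and Rosenbluth \cite{LR}.

We justify this picture and deduce global existence from it. The difficulty is that the dissipation degenerates as $\eps\searrow0$, whereas the nonlinearity does not. When $\beta=0$, even the stability of $\mu$ in a neighborhood independent of $\eps$ requires the quadratic terms to cancel up to the order $\eps^4$. We obtain this cancellation from Maxwellians whose parameters depend on the guiding center.

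Without magnetic field, large data have global renormalized solutions \cite{DL}, which need not be unique for rough data according to the preprint \cite{OAI}. For blow-up with very hard potentials see \cite{JSWZZ}. Global strong solutions are known near a Maxwellian \cite{Uk,GMM}, near vacuum \cite{IS}, near space homogeneous states \cite{AEP,GMM}, and for large amplitudes with small relative entropy \cite{DHWY}. Our data need not belong to any of these classes. The closest analogue we know is the theorem of Babin, Mahalov and Nicolaenko \cite{BMN} on the Navier--Stokes equations with fast rotation. We borrow its general plan, which is to transfer the regularity of a lower dimensional limit to the full problem.

In one space dimension, large data were treated for truncated kernels in \cite{Cer,BCP,Wyn}, by means of the functional of Bony \cite{Bon}. Zhu \cite{Zhu} has recently proved global well-posedness for hard spheres, with pointwise bounds on every finite time interval. Thus the global solvability of \eqref{Par} for $\beta=0$ is not new. We need bounds that are uniform in time and allow a background, so we give a self-contained treatment of this auxiliary problem.

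For strong fields with collisions we refer to \cite{BE,HR,BW,BV}, which concern linear Boltzmann or Fokker--Planck collision operators. Gyroaveraged operators, including the bilinear Landau operator, are computed in \cite{BC}. We also use the splitting of large velocities of \cite{Caf,GMM}, time averaged coercivity in the spirit of \cite{Guo}, and a variant of the decomposition around local Maxwellians of \cite{LYY}.

The paper is organized as follows. Section \ref{Main} states the results. Section \ref{Line} deals with the collisions along one magnetic line. In Section \ref{Gyr} we average the linearized dissipation along the cyclotronic flow. The asymptotic models and the global existence theorems are established in Section \ref{Glob}. The local theory is in Appendix \ref{App}.

\section{The models and the main results}\label{Main}

We write $\jv v=(1+|v|^2)^{1/2}$ and
\[
\|h\|_{\infty,k}=\sup_{x,v}\jv v^k|h|,\qquad \tn h=\int_{\R^3}\|h(\cdot,v)\|_{H^2(\T^3)}\dd v .
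\]
Let $\mathscr S$ be the space of functions of $(x,v)$ with $\|\partial_{x,v}^\alpha h\|_{\infty,k}<\infty$ for all $\alpha,k$. A \emph{smooth solution} is a nonnegative solution which is $C^\infty$ in time with values in $\mathscr S$. Such solutions exist locally and are unique, see Proposition \ref{Local}. Throughout the paper
\[
\fin\in\mathscr S,\qquad\fin\ge0,\qquad \nin(\bar x)=\int_\T\!\int_{\R^3}\fin\dd v\dd z .
\]
We denote by $R_t$ the rotation that solves $\ddt R_tv={}^\perp(R_tv)/\eps$, $R_0=\mathrm{Id}$. The density in the rotating frame, $\tfe(t,x,v)=\fe(t,x,R_tv)$, satisfies
\begin{equation}\label{Rot}
\partial_t\tfe+R_tv\cdot\nabla_x\tfe=\cC(\tfe).
\end{equation}
The first result justifies the parallel model, with no preparation of the data.

\begin{thm}\label{ThFirst}
Let $\beta\ge0$. The problem \eqref{Par} has a global smooth solution $f$. For every $T>0$ there is $\eps_T>0$ such that, for $\eps\le\eps_T$, the smooth solution of \eqref{Bol} exists on $[0,T]$ and
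\[
\sup_{t\le T}\|\partial_x^\alpha(\tfe-f)(t)\|_{\infty,k}\le C_{T,\alpha,k}\,\eps\qquad\text{for all }\alpha,k .
\]
\end{thm}

In the presence of a background we obtain global regularity for all data. The motion across the lines is given by
\begin{equation}\label{Heat}
\partial_sn=\chi\,\Delta_{\bar x}n,\qquad n(0)=\nin,\qquad\chi=\frac{8\beta}{3\sqrt\pi}.
\end{equation}

\begin{thm}\label{ThBack}
Let $\beta>0$. For every nonnegative $\fin\in\mathscr S$ there are $\eps_0,c,C>0$ such that, for $\eps\le\eps_0$, the smooth solution of \eqref{Bol} is global and
\[
\tn{\fe(t)-\bar n\mu}\le Ce^{-c\eps^2t},\qquad t\ge0,\qquad\bar n=\int_{\T^2}\nin\dd\bar x .
\]
Moreover the two asymptotic models describe it uniformly in time:
\begin{equation}\label{Unif}
\lim_{\eps\searrow0}\ \sup_{t\ge0}\ \tn{\tfe(t)-f(t)-\big(n(\eps^2t)-\nin\big)\mu}=0 .
\end{equation}
\end{thm}

For the classical Boltzmann equation, $\beta=0$, we make an assumption on the five moments carried by each line,
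\[
\mathbf m(\bar x)=\int_\T\!\int_{\R^3}(1,v,|v|^2)\fin\dd v\dd z .
\]

\begin{thm}\label{ThPure}
Let $\beta=0$. There is a universal constant $\delta_0>0$ with the following property. For every nonnegative $\fin\in\mathscr S$ such that
\begin{equation}\label{Hyp}
\int_{\T^2}\mathbf m\dd\bar x=(1,0,3),\qquad\|\mathbf m-(1,0,3)\|_{H^2(\T^2)}\le\delta_0,
\end{equation}
there are $\eps_0,c,C>0$ such that, for $\eps\le\eps_0$, the smooth solution of \eqref{Bol} is global and satisfies, for all $t\ge0$,
\begin{equation}\label{Four}
\tn{\fe(t)-\mu}\le Ce^{-c\eps^4t},\qquad\Big\|\int_\T\!\int_{\R^3}\fe(t)\dd v\dd z-\nin\Big\|_{L^2(\T^2)}\le C\big(\eps+\eps^2\sqrt t\,\big).
\end{equation}
\end{thm}

By the second inequality, the density profile is frozen for $t\ll\eps^{-4}$. The exponent $4$ in the first one is therefore optimal whenever $\nin$ is not constant.

\begin{remark}
The condition \eqref{Hyp} limits neither the size of $\fin$, nor its entropy, nor its gradients. It holds, for instance, for $\fin=\rho(x)\mu(v)$ with any smooth $\rho\ge0$ such that $\int_\T\rho\dd z=1$. Vacuum regions are allowed in all three theorems.
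\end{remark}

\begin{remark}
When $\beta=0$ and \eqref{Hyp} fails, we prove only that the lifespan tends to infinity. The threshold $\eps_0$ depends on the datum and is not explicit. Curved or self-consistent fields and Coulomb collisions are not treated.
\end{remark}

\section{Collisions along a magnetic line}\label{Line}

In this section we prove that the solutions of \eqref{Par} are bounded uniformly in time and relax on each line. We set $\tQ(g,h)=Q(g,h)+Q(h,g)$ and $\cI f=f*|v|^{-1}$.

\subsection{The gain term}

Let $E_{v,w}$ be the plane through $v$ orthogonal to $v-w$. Carleman's representation reads
\begin{equation}\label{Carl}
Q^+(f,F)(v)=Q^+(F,f)(v)=\frac1\pi\int_{\R^3}\frac{F(w)}{|v-w|}\int_{E_{v,w}}f\dd S\dd w .
\end{equation}

\begin{lemma}\label{Point}
For $k\ge5$ and $f,F\ge0$ we have
\begin{align}
\jv v^kQ^+(f,F)&\le\|f\|_{\infty,k}\Big(\frac4{k-2}\nu[F]+C_k\|F\|_{\infty,k+3}\Big),\label{P1}\\
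\jv v^kQ^+(f,f)&\le\|f\|_{\infty,k}\Big(\frac8{k-2}\nu[f]+C_k\,\cI(\jv\cdot^2f)\Big),\label{P2}\\
\jv v^kQ^+(f,F)&\le C\|\jv\cdot^{k+2}f\|_{L^4_v}\|\jv\cdot^{k+2}F\|_{L^4_v}.\label{P3}
\end{align}
\end{lemma}

\begin{proof}
If $d$ is the distance from $E_{v,w}$ to the origin, then
\[
\int_{E_{v,w}}\jv y^{-k}\dd S(y)=\frac{2\pi}{k-2}(1+d^2)^{1-k/2},\qquad d^2\ge|v|^2-|w|^2 .
\]
For $\jv v\ge L_k\jv w$, with $L_k$ large, we get $\jv v^k(1+d^2)^{1-k/2}\le2|v-w|^2$. For the other $w$ we use $\jv v^k\le L_k^k\jv w^k$ and the boundedness of $\cI(\jv\cdot^{-3})$. This proves \eqref{P1}.

For \eqref{P2} we may restrict \eqref{Carl} to $|y|\ge|w|$, at the price of a factor $2$. Then $2\jv y^2\ge\jv v^2$, and the plane integral is at most $C_k\jv v^{2-k}$. We use this bound when $\jv v\le L_k\jv w$.

Finally, $\jv v\le\jv{v'}\jv{v'_*}$ reduces \eqref{P3} to $k=0$. By the Cauchy--Schwarz inequality and \eqref{Carl},
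\[
Q^+(f,F)^2\le Q^+(\jv\cdot^3f^2,\jv\cdot^{-3})\,Q^+(\jv\cdot^{-3},\jv\cdot^3F^2)\le4\,\cI(\jv\cdot^3f^2)\,\cI(\jv\cdot^3F^2),
\]
and $\cI G\le C\|\jv\cdot G\|_{L^2}$.
\end{proof}

These bounds give the local theory, which is proved in Appendix \ref{App}. The linearization of $\cC$ at $f$ is $\cC'(f)h=\tQ(f,h)+\beta Q(h,\mu)$.

\begin{pro}\label{Local}
Let $V=R_tv$ or $V=(0,0,v_3)$. All constants below are independent of $\eps$.
\begin{enumerate}
\item The problem $(\partial_t+V\cdot\nabla_x)f=\cC(f)$, $f(0)=\fin$, has a unique maximal smooth solution.
\item Assume that $\cI(\jv\cdot^2f)\le K$, or that $\|f\|_{\infty,5}\le K$, on $[0,T)$ with $T<\infty$. Then each norm $\|\partial_{x,v}^\alpha f\|_{\infty,k}$ is bounded on $[0,T)$ in terms of $K,T,\fin$, and $f$ extends beyond $T$.
\item Let $k\ge18$, $\bar f\ge0$ and $\|\bar f\|_{\infty,k+3}\le K$. Then a rapidly decreasing solution of $(\partial_t+V\cdot\nabla_x)h=\cC'(\bar f)h+\Sigma$ satisfies
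\[
\|h(t)\|_{\infty,k}\le2e^{C_{k,K}t}\Big(\|h(0)\|_{\infty,k}+\int_0^t\|\Sigma\|_{\infty,k}\dd s\Big).
\]
\end{enumerate}
\end{pro}

Transport along a line sees only the parallel component of the relative velocity. The next lemma bounds the gain term by the corresponding part of the collision frequency, plus a fraction of the loss term. For $A\ge2$ we put
\[
f^A=(f-A\one_{|v|\le A})_+,\qquad\nu_\parallel[\phi](v)=\int_{|v-w|\le9k\jv w}|v_3-w_3|\,\phi(w)\dd w .
\]

\begin{lemma}\label{Flat}
Let $k\ge260$, $f\ge0$, $F=f+\beta\mu$ and $g=\jv v^kf$. Then
\[
\int\jv v^kQ^+(f,F)\,g^7\dd v\le\frac14\int\nu[F]g^8\dd v+C_k\int\nu_\parallel[f^A]g^8\dd v+C_{k,A}\int g^7\,\cI f\dd v .
\]
\end{lemma}

\begin{proof}
Write $u=v-v_*$ and $v'=v_*+\cc|u|\omega$, where $|\omega|=1$ and $\cc=\omega\cdot u/|u|\in[0,1]$. Let $\sn=\sqrt{1-\cc^2}$. Under $\dd\sigma$, the direction $\omega$ has density $\cc/\pi$ on a hemisphere, and $\cc$ has the law $2\cc\dd\cc$. For fixed $v_*$, polar coordinates for $u$ give
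\begin{equation}\label{Canc}
\iint|u|\,b(\cc)\psi(v')\dd\sigma\dd v=\int_0^12\cc^{-3}b(\cc)\dd\cc\int|y-v_*|\psi(y)\dd y .
\end{equation}
We have $v'=\cc^2v+\sn^2v_*+\cc\sn|u|e$, with a unit vector $e\perp u$. Since $|u||e\cdot v|\le|v\wedge v_*|$, it follows that $\jv{v'}\le\cc\jv v+\sn\jv{v_*}$. Using $(1+1/2k)^k\le2$, and $2\cc\le\sqrt\cc$ for $\cc\le1/4$, we deduce
\begin{align}
\jv{v'}^k&\le2\cc^k\jv v^k+C_k\jv{v_*}^k,\label{Pov}\\
\jv{v'}^k&\le\big(2\cc^{k/2}+2^k\one_{\cc\ge1/4}\one_{|u|\le9k\jv{v_*}}\big)\jv v^k\qquad\text{if }\cc\jv v\ge\sn\jv{v_*}.\label{Pov2}
\end{align}
The integral to be estimated is $\int|u|fF_*\jv{v'}^kg(v')^7$. For its part $\beta f\mu_*$ we use \eqref{Pov}. For its part $ff_*$ we use \eqref{Pov2}, together with the symmetry $v\leftrightarrow v_*$, which exchanges $\cc$ and $\sn$. We split $f_*=f^A_*+(f-f^A)_*$ in the term with indicators. The result is at most
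\[
4\int|u|\cc^{k/2}F_*\,g\,g(v')^7+2^{k+1}\!\!\int_{\cc\ge1/4,\ |u|\le9k\jv{v_*}}\!\!|u|f^A_*\,g\,g(v')^7+C_{k,A}\int Q^+(f,\jv\cdot^k\mu)\,g^7 .
\]
By \eqref{Carl} the last term is bounded by $C_{k,A}\int g^7\cI f$. By $g\,g(v')^7\le g^8+g(v')^8$ and \eqref{Canc}, the first one is bounded by $\frac{32}{k-4}\int\nu[F]g^8\le\frac18\int\nu[F]g^8$.

For the middle term let $0<\vartheta<1$. The set $|\omega_3|\le\vartheta^8$ has $\sigma$-measure at most $4\vartheta^8$, and there we use $g\,g(v')^7\le\vartheta^{-7}g^8+\vartheta g(v')^8$. On the complement we use $g\,g(v')^7\le\vartheta g^8+\vartheta^{-1}g(v')^8$, together with
\[
|v'-v_*|\le\vartheta^{-8}|v'_3-v_{*3}|,\qquad|v'-v_*|\le|u|\le9k\jv{v_*}.
\]
By \eqref{Canc} the middle term is at most $C_k\vartheta\int\nu[f]g^8+C_k\vartheta^{-9}\int\nu_\parallel[f^A]g^8$. It remains to choose $\vartheta$ small.
\end{proof}

\subsection{Counting the collisions}

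We now fix $\bar x$ and consider the smooth solution $f(t,z,v)$ of \eqref{Par} on its interval of existence. The constants will not depend on $\bar x$. We put $\D=\partial_t+v_3\partial_z$, $F=f+\beta\mu$ and
\[
\mathfrak d(t)=\int|u|\Big[\big(\sqrt{f'f'_*}-\sqrt{ff_*}\big)^2+\beta\big(\sqrt{f'\mu'_*}-\sqrt{f\mu_*}\big)^2\Big]\dd\sigma\dd v_*\dd v\dd z .
\]
The $H$-theorem states that $\ddt\iint f\log(f/\mu)\le-\mathfrak d$. With the conservation of mass it gives
\begin{equation}\label{Ent}
\sup_t\iint f\,(1+|v|^2+\log^+f)\dd v\dd z+\int\mathfrak d\dd t\le C .
\end{equation}
For a time interval $I$ we set $d(I)=\int_I\mathfrak d\dd t$ and $q(I)=\int_I\|\cC(f)\|_{L^1_{z,v}}\dd t$. Following \cite{Bon,Cer}, we count crossings of particles and combine the count with the entropy production.

\begin{lemma}\label{Count}
For all $I$, $z$ and $v$ we have
\begin{align}
q(I)&\le C\sqrt{(1+|I|)\,d(I)},\label{C1}\\
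\int_I\nu_\parallel[f^A](t,z+tv_3,v)\dd t&\le C_k(1+|I|)(\log A)^{-1/2}+q(I).\label{C2}
\end{align}
If $\beta>0$ or $\inf\nin>0$, there is also $\lambda>0$ such that
\begin{equation}\label{C3}
\int_I\nu[F](t,z+tv_3,v)\dd t\ge\lambda|I|-C .
\end{equation}
\end{lemma}

\begin{proof}
Let $\{y\}\in[0,1)$ be the fractional part. For $\phi=f$ or $\phi=f^A$ we have $|\D\phi|\le|\cC(f)|$ and
\begin{multline}\label{Saw}
\ddt\int_\T\{y-z-tv_3\}\phi(t,y,w)\dd y\\
=(w_3-v_3)\Big[\int_\T\phi(t,y,w)\dd y-\phi(t,z+tv_3,w)\Big]+\int_\T\{y-z-tv_3\}\D\phi\dd y .
\end{multline}
Consider the collision rates $\Lambda=\int|u|ff_*$ and $\Lambda_\parallel=\int|u_3|ff_*$, integrated over $z,v,v_*$. The functional
\[
J(t)=\int\mathrm{sign}(w_3-v_3)\,\{y-z\}\,f(t,z,v)f(t,y,w)\dd y\dd w\dd z\dd v
\]
is bounded. The same computation as in \eqref{Saw} gives $J'\le C-\Lambda_\parallel+C\|\cC(f)\|_{L^1}$.

The directions with $|\sigma_3|\ge1/2$ have measure $1/2$, and $ff_*\le2f'f'_*+2(\sqrt{f'f'_*}-\sqrt{ff_*})^2$. Exchanging the velocities before and after collision, we get
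\[
\Lambda\le4\int|u|\one_{|u_3|\ge|u|/2}\,ff_*+4\mathfrak d\le8\Lambda_\parallel+4\mathfrak d .
\]
Hence $\int_I\Lambda\le C(1+|I|+q(I))$. By the Cauchy--Schwarz inequality, $\|\cC(f)\|_{L^1}\le C\sqrt{\mathfrak d\,(1+\Lambda)}$. Therefore $q^2\le Cd\,(1+|I|+q)$, which gives \eqref{C1} because $d\le C$.

For \eqref{C2} take $\phi=f^A$. Multiply \eqref{Saw} by $\mathrm{sign}(w_3-v_3)\one_{|v-w|\le9k\jv w}$ and integrate in $w$ and $t$. It suffices to note that $\iint\jv wf^A\le C(\log A)^{-1/2}$, by \eqref{Ent}.

The bound \eqref{C3} is clear if $\beta>0$. If $\inf\nin>0$, then \eqref{Ent} prevents the mass from concentrating near a plane $w_3=v_3$. Thus $\iint|w_3-v_3|f\dd w\dd y\ge2\lambda$ for some $\lambda>0$. By \eqref{Saw} with $\phi=f$, the integral in \eqref{C3} is at least $2\lambda|I|-C-q(I)$, and we conclude by \eqref{C1}.
\end{proof}

\subsection{Uniform bounds and relaxation}

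We define the equilibrium of the line $\bar x$ as follows. If $\beta>0$ it is $M=\nin(\bar x)\mu$. If $\beta=0$ it is the Maxwellian $M(\bar x,v)$ with moments $\mathbf m(\bar x)$.

\begin{pro}\label{Relax}
The smooth solution of \eqref{Par} is global. If $\beta>0$ or $\inf\nin>0$, then $\|f(t)-M\|_{\infty,k}\to0$ as $t\to\infty$, for every $k$.
\end{pro}

\begin{proof}
We first assume that $\beta>0$ or $\inf\nin>0$. By \eqref{C3} we can fix $\tau_0$ such that the integral of $\nu[F]$ along any characteristic, over a time $\tau_0$, exceeds $1$.

\emph{Step 1. Compactness of the term $\cI f$.} Let $g=\jv v^kf$, with $k\ge260$. For $I=[t_0,t_1]$ with $|I|\le\tau_0$, put
\[
Y(t)=\iint g^8,\qquad Z_1=\int_I\iint\nu[F]g^8,\qquad Z=\iint\sup_{t\in I}g(t,z+tv_3,v)^8\dd v\dd z .
\]
We claim that, for every $\eta>0$,
\begin{equation}\label{Comp}
\|\cI f\|_{L^8(I\times\T\times\R^3)}\le\eta Z^{1/8}+C_\eta .
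\end{equation}
Splitting the kernel $|v|^{-1}$ near the origin gives $\|\cI f\|_{L^8_v}\le\eta\|f\|_{L^8_v}+C_\eta\rho$, where $\rho=\int f\dd v$. It is therefore enough to prove the same bound for $\|\rho\|_{L^8(I\times\T)}$.

Let $\gamma(z,v_3)=\int\sup_{t\in I}f(t,z+tv_3,v)\dd v_1\dd v_2$, so that $\|\jv{v_3}^2\gamma\|_{L^8}\le CZ^{1/8}$. Then
\[
\rho(t,z)^2\le\iint\gamma(z-ta,a)\gamma(z-tb,b)\dd a\dd b=\rho_1^2+\rho_2^2,
\]
where $\rho_1^2$ corresponds to $|a-b|\le\delta$ and $\rho_2^2$ to $|a-b|>\delta$. Clearly $\|\rho_1\|_{L^8}\le C\sqrt\delta Z^{1/8}$. For $|a-b|>\delta$ and $\phi,\psi\ge0$ we have
\[
\int_I\int_\T\phi(z-ta)\psi(z-tb)\dd z\dd t\le(\tau_0+1/\delta)\|\phi\|_{L^1}\|\psi\|_{L^1}.
\]
With H\"older's inequality in $(a,b)$ this yields $\|\rho_2\|_{L^{16}}\le C_\delta Z^{1/8}$. Now $\rho\le\rho_1+\min(\rho,\rho_2)$. Interpolation between $L^1$ and $L^{16}$ bounds the last term in $L^8$ by $C_\delta(Z^{1/8})^{14/15}$. This proves \eqref{Comp}.

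\emph{Step 2. Weighted $L^8$ bounds.} Let $W=\int_I\iint\jv v^kQ^+(f,F)g^7$. Integrating the equation for $g^8$ along the characteristics gives
\[
Y(t_1)+8Z_1=Y(t_0)+8W,\qquad Z\le Y(t_0)+8W .
\]
The term $\int_I\iint\nu_\parallel[f^A]g^8$ is at most $Z$ times the right hand side of \eqref{C2}. We choose $A$ large, then $d_0$ small, and then $\eta$ small. For $d(I)\le d_0$, Lemmas \ref{Flat}, \ref{Count} and \eqref{Comp} give $8W\le2Z_1+Z/100+C$. It follows that $Z\le2Y(t_0)+C$, and then
\begin{equation}\label{Step}
Y(t_1)+6Z_1\le1.02\,Y(t_0)+C .
\end{equation}
Since $Q^+\ge0$, the function $g$ dominates the solution of $\D g+\nu[F]g=0$ with the same value at $t_0$. If $|I|=\tau_0$, this implies $8Z_1\ge Y(t_0)/2$, whence $Y(t_1)\le\frac23Y(t_0)+C$.

Cut the time axis into consecutive intervals, each one ending when $|I|$ reaches $\tau_0$ or $d(I)$ reaches $d_0$. By \eqref{Ent}, only a bounded number of them end for the second reason. Therefore $\sup_tY(t)\le C_k$.

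\emph{Step 3. Pointwise bounds.} Suppose that $|\D h+\nu[F]h|\le\jv v^{-k}a(t,z)$. By \eqref{C3},
\begin{equation}\label{Duh}
\jv v^k|h(t,z,v)|\le Ce^{-\lambda t}\|h(0)\|_{\infty,k}+C\int_0^te^{-\lambda s}a(t-s,z-sv_3)\dd s .
\end{equation}
Since $\int\jv v^{-4}a(z-sv_3)^4\dd v\le C(1+1/s)\|a\|_{L^4(\T)}^4$, we also have
\begin{equation}\label{Duh2}
\sup_z\|\jv\cdot^{k-1}h(t,z)\|_{L^4_v}\le Ce^{-\lambda t}\|h(0)\|_{\infty,k}+C\int_0^te^{-\lambda s}(1+s^{-1/4})\|a(t-s)\|_{L^4(\T)}\dd s .
\end{equation}
Take $h=f$, and let $a$ be the right hand side of \eqref{P3}. By Step 2, $a$ is bounded in $L^4(\T)$. Then \eqref{Duh2}, valid for every large $k$, shows that $a$ is bounded in $L^\infty$. By \eqref{Duh}, $\sup_t\|f(t)\|_{\infty,k}\le C_k$, and $f$ is global by Proposition \ref{Local}.

If $\beta=0$ and $\inf\nin=0$, we take $\tau_0=1$ and $\lambda=0$, and use only \eqref{Step}. The same steps give bounds on finite time intervals, and $f$ is again global.

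\emph{Step 4. Relaxation.} Fix $\bar x$ and $t_j\to\infty$. We claim that a subsequence of $f(t_j+\cdot)$ converges to $M$ in $L^1((0,1)\times\T\times\R^3)$.

For $\beta=0$, a theorem of Lions \cite{Lio} on periodic solutions states that a subsequence converges in this space to a Maxwellian independent of time and position. By Step 3 the limit has the same moments as $M$.

For $\beta>0$, we apply the spectral gap of $Q(\cdot,\mu)$, recalled in Section \ref{Gyr}, to $\sqrt{f\mu}$. It gives $\|f-\rho\mu\|_{L^1}^2\le C\mathfrak d$. The functions $f$ and $\D f$ are bounded in $L^2$ with all weights, so $\rho(t_j+\cdot)$ is relatively compact by the averaging lemma \cite{GLPS}. By \eqref{C1} any limit satisfies $\D(\rho\mu)=0$, and hence is constant. The claim follows.

The relative entropy $\iint f\log(f/M)\dd v\dd z$ is nonincreasing in $t$ and continuous in $\bar x$. It tends to $0$ by the claim and Step 3. By Dini's theorem the convergence is uniform in $\bar x$. The Csisz\'ar--Kullback inequality and Step 3 show that $h=f-M$ tends to $0$ in all weighted $L^4_{z,v}$ norms, uniformly in $\bar x$. Finally
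\[
|\D h+\nu[F]h|=|Q^+(h,F+M)-M\nu[h]|\le C_k\jv v^{-k}\|\jv\cdot^{k+2}h\|_{L^4_v}.
\]
Applying \eqref{Duh2} and then \eqref{Duh} concludes the proof.
\end{proof}

\section{Averaging the dissipation along the cyclotronic flow}\label{Gyr}

This section contains the estimates near equilibrium. They are uniform for $0\le\eps\le1/2\pi$, with the convention
\[
\cG=\pv\cdot\nabla_v,\qquad\cT_\eps=v\cdot\nabla_x+\eps^{-1}\cG\quad(\eps>0),\qquad\cT_0=v_3\partial_z .
\]
If $\beta=0$ we set $n\equiv1$. If $\beta>0$, then $n=n(t,\bar x)\ge0$ is a given function, bounded together with all its derivatives. We write
\[
Lh=\tQ(\mu,h),\qquad L^bh=Q(h,\mu),\qquad\cL=\cC'(n\mu)=nL+\beta L^b .
\]
The operators $L$ and $L^b$ are symmetric and nonpositive in $L^2(\mu^{-1}\dd v)$. Their kernels are $\mathrm{span}\{1,v,|v|^2\}\mu$ and $\R\mu$, respectively. On the orthogonal complement of its kernel, each of them is coercive for the norm of $L^2(\jv v\mu^{-1}\dd v)$, see \cite{CIP,LMT}. Let $\cN$ be the kernel of $L$ if $\beta=0$, and that of $L^b$ if $\beta>0$. Let $P$ be the orthogonal projection on $\cN$.

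We equip $H^2(\T^3)$ with the norm $|\phi|^2_2=\sum_{|\alpha|\le2}\kappa^{2|\alpha|}\|\partial^\alpha\phi\|_{L^2}^2$, and put
\[
\|h\|^2=\int|h(\cdot,v)|_2^2\,\frac{\dd v}\mu,\qquad\|h\|_\pm=\|\jv v^{\pm1/2}h\|,
\]
\[
\|r\|_X=\int\jv v^k|r(\cdot,v)|_2\dd v,\qquad\|r\|_{X_+}=\|\jv vr\|_X .
\]
The scalar product of $\|\cdot\|$ is denoted $(\cdot,\cdot)$. The group $e^{-s\cT_\eps}$ preserves all these norms, and $\|h\|_{X_+}\le C\|h\|_-$. The commutators of $n$ with derivatives carry a factor $\kappa$. For $\kappa$ small we thus have
\begin{equation}\label{Coer}
-(\cL h,h)\ge c\|(1-P)h\|_+^2,\qquad\|\cL h\|_-\le C\|(1-P)h\|_+ .
\end{equation}
As $H^2$ is an algebra, the usual bilinear estimates hold:
\begin{equation}\label{Bil}
\|Q(g,h)\|_-\le C(\|g\|\|h\|_++\|g\|_+\|h\|),\qquad\|Q(g,h)\|_X\le C(\|g\|_X\|h\|_{X_+}+\|g\|_{X_+}\|h\|_X).
\end{equation}
Both follow from the weak form of $Q$ and $|u|\le\jv v+\jv{v_*}$. The first uses the Cauchy--Schwarz inequality and $\mu\mu_*=\mu'\mu'_*$, and the second uses $\jv{v'}\le\jv v+\jv{v_*}$.

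\subsection{Large velocities}

Our solutions approach equilibrium only with polynomial weights. We recover Gaussian weights by the splitting of \cite{Caf,GMM}.

\begin{lemma}\label{Split}
For $\kappa$ small and $k$ large, we can write $\cL=\cA+\cB$, where $\|\cA r\|\le C\|r\|_X$, and where the solutions of $(\partial_t+\cT_\eps)r=\cB r+\Sigma$ satisfy, for some $\lambda>0$,
\begin{equation}\label{Diss}
\ddt\|r\|_X+2\lambda\|r\|_{X_+}\le\|\Sigma\|_X .
\end{equation}
\end{lemma}

\begin{proof}
We have $L=K-\nu[\mu]$ and $L^b=K^b-\nu[\mu]$, with $K^br=Q^+(r,\mu)$ and $Kr=2K^br-\mu\nu[r]$. By \eqref{Pov}, both kernels satisfy
\[
\int|K(v,w)|\jv v^k\dd v\le\frac Ck\jv w^{k+1}+C_k\jv w .
\]
For bounded $w$, \eqref{Carl} shows that they are $O(e^{-|v|^2/4}/|v-w|)$. We truncate them to the set $|v|,|w|\le\varrho$, $|v-w|\ge1/\varrho$. This defines $\cA$. For $\varrho$ large, the remainders have norm at most $2C/k$ from $X_+$ to $X$.

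Multiplication by $n$ has norm at most $\sup n+C\kappa$ in $H^2$, and the $H^2$ scalar product of $(n+\beta)\phi$ with $\phi$ is at least $(\beta+\inf n-C\kappa)|\phi|_2^2$. Since $\beta+\inf n>0$, the term $-(n+\beta)\nu[\mu]$ absorbs the remainders for $k$ large.
\end{proof}

From now on $\kappa$ and $k$ are fixed. They are universal if $\beta=0$.

\begin{lemma}\label{Red}
There is $\delta_1>0$, independent of $\eps$ and $T$, with the following property. Assume that $\fe$ exists up to time $T$, and that $\fe(T)=F_T+r_T$ with $\|F_T-n\mu\|+\|r_T\|_X<\delta_1$. Then there is a pair $(F,r)$, equal to $(F_T,r_T)$ at time $T$, which can be continued as long as $\|F-n\mu\|+\|r\|_X\le\delta_1$. During that time the smooth solution $\fe$ exists, $\fe=F+r$, and
\begin{equation}\label{EqF}
(\partial_t+\cT_\eps)F=\cC(F)+\cA r,\qquad\ddt\|r\|_X+\lambda\|r\|_{X_+}\le0 .
\end{equation}
\end{lemma}

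\begin{proof}
We couple the equation for $F$ with
\[
(\partial_t+\cT_\eps)r=\cB r+\tQ(F-n\mu,r)+Q(r,r).
\]
By \eqref{Coer}--\eqref{Diss}, the contraction principle solves this system on short time intervals for small data. The norms used are $\sup_t\|\cdot\|+(\int\|\cdot\|_+^2)^{1/2}$ for $F-n\mu$, and $\sup_t\|\cdot\|_X+\int\|\cdot\|_{X_+}$ for $r$. The inequality in \eqref{EqF} follows from \eqref{Bil} and \eqref{Diss} if $\delta_1$ is small.

The sum $F+r$ solves \eqref{Bol}. Let $w=\fe-F-r$, and let $\bar f$ be the mean of the two solutions. Then $(\partial_t+\cT_\eps)w=\cL w+\tQ(\bar f-n\mu,w)$. While $\|\bar f-n\mu\|_X$ is small, we get
\[
\ddt\|w\|_X\le C(1+\|\bar f-n\mu\|_{X_+})\|w\|_X .
\]
By Gronwall's lemma and continuity, $w=0$ as long as $\fe$ exists.

It remains to exclude a blow-up of $\fe$. The function $\Phi(t,v)=\sup_x\tfe$ is bounded in $L^1(\jv v^2\dd v)$, and
\[
\Phi(t)\le\Phi(T)+\int_T^tQ^+(\Phi,\Phi+\beta\mu)\dd s .
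\]
The mean of $|y-\cdot|^{-1}$ over a sphere of diameter $|u|$ is at most $2/|u|$, for any $y$. Hence
\[
\cI\big(\jv\cdot^2Q^+(\Phi,\Psi)\big)\le4\,\|\jv\cdot^2\Phi\|_{L^1}\|\jv\cdot^2\Psi\|_{L^1}.
\]
Thus $\cI(\jv\cdot^2\Phi)$ is bounded on finite intervals, and Proposition \ref{Local} applies.
\end{proof}

\subsection{The averaged dissipation}

Let $m$ be the Fourier multiplier defined, for $\ell\in\mathbb Z^3$, by
\[
m(\ell)=1\quad\text{if }\ell_3\ne0,\qquad m(\ell)=\min(1,\eps\jv\ell)\quad\text{if }\ell_3=0 .
\]
We write $Ph=a\mu$ if $\beta>0$, and $Ph=\big(a+b\cdot v+e\frac{|v|^2-3}2\big)\mu$ if $\beta=0$. The dissipation is measured by
\[
\cD(h)^2=\|(1-P)h\|_+^2+
\begin{cases}|ma|_2^2,&\beta>0,\\[2pt]|m^2a|_2^2+|m(b,e)|_2^2,&\beta=0.\end{cases}
\]
We denote by $\cD^*(\Sigma)=\sup\{(\Sigma,h):\cD(h)\le1\}$ its dual, and we put $\bar h=P\int h\dd x$. Notice that $\cD^*(\Sigma)\le\|\Sigma\|_-$ if $P\Sigma=0$. We also introduce the shift to the guiding center,
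\[
(Sh)(x,v)=h(x+\eps\,\pv,v),\qquad\cT_\eps S=S(v_3\partial_z+\eps^{-1}\cG)\quad(\eps>0).
\]
Finally, let $\tau\in[1,2]$ be a multiple of $2\pi\eps$, with $\tau=1$ if $\eps=0$.

\begin{lemma}\label{Obs}
The operators $S^{\pm1}$ and $e^{-s\cT_\eps}$ are uniformly bounded for $\cD$. Moreover
\begin{equation}\label{ObsIn}
\cD(h)^2\le C\Big(\|(1-P)h\|_+^2+\frac1\tau\int_0^\tau\|(1-P)e^{-s\cT_\eps}h\|^2\dd s+\eps^2\|\bar h\|^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
We work on one Fourier mode $\ell$. Up to a rotation of $v$, which commutes with $P$, each of these operators is the multiplication by some $e^{i\eta\cdot v}$, with $\min(1,|\eta|)\le Cm$. For $e^{-s\cT_\eps}$ we have $|\eta_3(s)|=2\pi s|\ell_3|$. The perpendicular part of $\eta(s)$ runs at constant speed, with period $2\pi\eps$, over a circle through the origin of radius $\varrho=2\pi\eps|(\ell_1,\ell_2)|$.

The multiplication preserves $\|\cdot\|_+$, so it suffices to consider $h=\phi\in\cN$, both for the boundedness and for \eqref{ObsIn}. If $\beta>0$, everything follows from $\|(1-P)e^{i\eta\cdot v}\mu\|^2=1-e^{-|\eta|^2}$ and $\|(e^{i\eta\cdot v}-1)\mu\|_+\le C|\eta|$.

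Let $\beta=0$. For $|\eta|\le1$ we have $Pe^{i\eta\cdot v}\phi=\phi+O(|\eta|\|\phi\|)$ and
\begin{multline}\label{Tay}
(1-P)e^{i\eta\cdot v}\phi=i(1-P)\Big[(\eta\cdot v)\Big(\big(b+\tfrac i2a\eta\big)\cdot v+e\tfrac{|v|^2-3}2\Big)\mu\Big]\\
+O\big(|\eta|^2|(b,e)|+|\eta|^3|a|\big).
\end{multline}
This gives the boundedness.

For $\eta\ne0$ and $\phi\neq0$, the function $e^{i\eta\cdot v}\phi$ is not in $\cN$. Its projection tends to $0$ as $|\eta|\to\infty$. By compactness,
\[
\|(1-P)e^{i\eta\cdot v}\phi\|\ge c(\varrho_0)\|\phi\|\qquad\text{for }|\eta|\ge\varrho_0>0 .
\]
This proves \eqref{ObsIn} when $\ell_3\ne0$ or $\varrho\ge\varrho_0$, because $|\eta(s)|\ge\min(1,\varrho_0)$ for at least half of the times $s$.

Let now $\ell_3=0$ and $0<\varrho<\varrho_0$. The bracket in \eqref{Tay} belongs to $\cN$ only if it vanishes. Indeed, it contains a cubic term if $e\neq0$, and otherwise it involves a quadratic form of rank at most two. By compactness and homogeneity, the main term of \eqref{Tay} has norm at least $c|\eta|(|b+\frac i2a\eta|+|e|)$. For $\varrho=1$, the mean of the square of this quantity over the circle is comparable to a positive definite form in $(a,b,e)$. By scaling, the mean is at least $c(\varrho^2|(b,e)|^2+\varrho^4|a|^2)$. This absorbs the remainder in \eqref{Tay} if $\varrho_0$ is small.

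The remaining modes have $\ell_3=0$ and $\varrho=0$. They are covered by $\eps^2\|\bar h\|^2$ if $\eps>0$, and $m$ vanishes on them if $\eps=0$.
\end{proof}

\begin{pro}\label{Hypo}
There is a quadratic form $\cE$, with $\frac12\|h\|^2\le\cE(h)\le\|h\|^2$, such that the solutions of $(\partial_t+\cT_\eps)h=\cL h+\Sigma_1+\Sigma_2$ satisfy
\[
\ddt\cE(h)+c\,\cD(h)^2\le C\big(\eps^2\|\bar h\|^2+\cD^*(\Sigma_1)^2+\|h\|\|\Sigma_2\|\big).
\]
\end{pro}

\begin{proof}
Put $\cE(h)=\|h\|^2-\gamma(Gh,h)$, where $0<\gamma\le1/2$ and
\[
G=\int_0^\tau(1-s/\tau)\,e^{s\cT_\eps}(1-P)e^{-s\cT_\eps}\dd s .
\]
An integration by parts in $s$ gives
\[
\ddt\cE=\gamma\|(1-P)h\|^2-\frac\gamma\tau\int_0^\tau\|(1-P)e^{-s\cT_\eps}h\|^2\dd s+2(\cL h+\Sigma_1+\Sigma_2,h-\gamma Gh).
\]
By Lemma \ref{Obs} we have $\cD(Gh)\le C\|Gh\|_+\le C\cD(h)$. In particular $|(\cL h,Gh)|\le C\|(1-P)h\|_+\cD(h)$. We conclude by \eqref{Coer}, \eqref{ObsIn} and Young's inequality, with $\gamma$ small.
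\end{proof}

\section{Asymptotic models and global solutions}\label{Glob}

\subsection{The parallel model}

\begin{proof}[ (of Theorem \ref{ThFirst})]
The solution $f$ is global by Proposition \ref{Relax}. Let $y(t,v)=\eps(\pv-{}^\perp(R_tv))$. Then $|y|\le2\eps|v|$, and $\partial_ty$ is the perpendicular part of $R_tv$. The function $\fa(t,x,v)=f(t,x-y(t,v),v)$ is nonnegative and satisfies
\[
(\partial_t+R_tv\cdot\nabla_x)\fa=\cC(f)(t,x-y,v)=\cC(\fa)+O(\eps),\qquad\fa=f+O(\eps).
\]
By \eqref{P3}, the errors are $O(\eps)$ on $[0,T]$ in every norm $\|\partial_x^\alpha\cdot\|_{\infty,k}$. The difference $h=\tfe-\fa$ vanishes at $t=0$ and solves
\[
(\partial_t+R_tv\cdot\nabla_x)h=\cC'(\bar f)h+O(\eps),\qquad\bar f=\tfrac12(\tfe+\fa)\ge0 .
\]
As long as $\|h\|_{\infty,18}\le1$, part 2 of Proposition \ref{Local} bounds all the norms of $\tfe$ independently of $\eps$. Part 3 then gives $\|h\|_{\infty,k}\le C_{T,k}\eps$. For $\eps$ small, the solution therefore exists up to time $T$. Each derivative $\partial_x^\alpha h$ solves the same linear equation, with a source which is $O(\eps)$ by induction on $|\alpha|$.
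\end{proof}

To enter the regime of Section \ref{Gyr}, we need the relaxation of $f$ to hold with two derivatives in $x$.

\begin{pro}\label{RelaxX}
Assume that $\beta>0$, or that $\beta=0$ and \eqref{Hyp} holds with $\delta_0$ small enough. Then $\|f(t)-M\|_X\to0$ as $t\to\infty$.
\end{pro}

\begin{proof}
We use Section \ref{Gyr} with $\eps=0$, and with $n=\nin$ if $\beta>0$. Let $\Pi=P\int_\T\dd z$. The function $h=f-M$ satisfies $\Pi h=0$ and
\[
\D h=\cL h+\Sigma,\qquad\Sigma=\tQ(M-n\mu,h)+Q(h,h).
\]
If $\beta>0$, then $M=n\mu$. If $\beta=0$, then $\|M-\mu\|_{X_+}\le C\delta_0$ and $\inf\nin>0$. The inequality $|\phi\psi|_2\le C(\|\phi\|_{L^\infty}|\psi|_2+|\phi|_2\|\psi\|_{L^\infty})$ gives
\[
\|Q(h,h)\|_X\le C\|h\|_{\infty,k+5}\|h\|_{X_+}.
\]
By Proposition \ref{Relax}, we have $\|\Sigma\|_X\le\eta\|h\|_{X_+}$ for $t\ge T_1$, where $\eta$ is as small as we wish if $\delta_0$ is small and $T_1$ is large.

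For $t_0\ge T_1$ we write $h=r+w$, where
\[
\D r=\cB r+\Sigma,\quad r(t_0)=h(t_0),\qquad\D w=\cL w+\cA r,\quad w(t_0)=0 .
\]
The projection $\Pi$ commutes with $\cL-\cT_0$, and $\cD\ge c\|\cdot\|$ on its kernel. By Proposition \ref{Hypo}, the semigroup of $\cL-\cT_0$ decays exponentially on this kernel. Since $\Pi w=-\Pi r$, we get
\[
\|w(t)\|\le C\|r(t)\|_X+C\int_{t_0}^te^{-c(t-s)}\|r(s)\|_X\dd s .
\]
Thus $\int_{t_0}^t\|\Sigma\|_X\le C\eta\int_{t_0}^t\|r\|_{X_+}$, which is absorbed in \eqref{Diss}. It follows that
\[
\sup_{t\ge t_0}\|h(t)\|_X+\int_{t_0}^\infty\|h\|_X\dd t\le C\|h(t_0)\|_X\qquad\text{for every }t_0\ge T_1 .
\]
This implies $\|h(t)\|_X\to0$.
\end{proof}

\subsection{Diffusion through the background}

\begin{proof}[ (of Theorem \ref{ThBack})]
We take $n=n(\eps^2t,\bar x)$ in Section \ref{Gyr}, where $n$ solves \eqref{Heat}. By the maximum principle, $n$ is nonnegative and its derivatives are bounded in terms of $\nin$. Hence the space $X$ can be taken to be the same as in Proposition \ref{RelaxX}. Consider
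\[
\fa=n\mu+\eps f_1+\eps^2f_2,
\]
\[
f_1=(\pv\cdot\nabla n)\mu,\qquad f_2=\tfrac12(\pv\cdot\nabla)^2n\,\mu+\beta L^b\big((v\cdot\nabla n)\mu\big).
\]
We have $Lf_1=0$, and $\cG$ commutes with $L^b$. Therefore
\[
\cG f_1+v\cdot\nabla n\,\mu=0,\qquad\cG f_2+v\cdot\nabla f_1=\cL f_1 .
\]
The residual $\Sigma=(\partial_t+\cT_\eps)\fa-\cC(\fa)$ is thus
\[
\Sigma=\eps^2\big[\partial_sn\,\mu+v\cdot\nabla f_2-\cL f_2-Q(f_1+\eps f_2,f_1+\eps f_2)\big]+\eps^3\partial_s(f_1+\eps f_2).
\]
The bracket has zero integral in $v$. This follows from \eqref{Heat} and from
\[
-\int v_1L^b(v_1\mu)\dd v=\frac12\iint|u|u_1v_1\,\mu\mu_*=\frac1{12}\iint|u|^3\mu\mu_*=\frac8{3\sqrt\pi}.
\]
Every term of $\Sigma$ contains a derivative of $n$, and $\cD\ge c\eps\|\cdot\|$. Consequently
\[
\cD^*(\Sigma)\le C\eps^2e^{-c\eps^2t},\qquad\|\fa-n\mu\|_+\le C\eps e^{-c\eps^2t}.
\]

Let $\delta>0$ be small. By Proposition \ref{RelaxX} we can choose $T$ such that $\|f(t)-\nin\mu\|_X\le\delta/2$ for $t\ge T$. By Theorem \ref{ThFirst}, $\|\fe(T)-\fa(T)\|_X\le\delta$ for $\eps$ small. We apply Lemma \ref{Red} with $F_T=\fa(T)$. Then $\|r(t)\|_X\le\delta e^{-\lambda(t-T)}$, and $w=F-\fa$ solves
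\[
(\partial_t+\cT_\eps)w=\cL w+\tQ(\fa-n\mu,w)+Q(w,w)-\Sigma+\cA r,\qquad w(T)=0 .
\]
The functions $\fe$ and $\fa$ have the same total mass, so $\|\bar w\|\le C\|r\|_X$. Since $Q(Pw,Pw)=0$, \eqref{Bil} gives
\[
\cD^*(Q(w,w))\le C\|w\|\cD(w),\qquad\cD^*\big(\tQ(\fa-n\mu,w)\big)\le C\eps e^{-c\eps^2t}\big(\|w\|+\cD(w)\big).
\]
As long as $\|w\|$ is small, Proposition \ref{Hypo} yields, for $\cE=\cE(w)$,
\[
\cE'+c\eps^2\cE\le C\eps^2e^{-c\eps^2t}(\cE+\eps^2)+C\delta e^{-\lambda(t-T)}(\sqrt\cE+\delta).
\]
The coefficient of $\cE$ on the right has an integral bounded independently of $\eps$. By Gronwall's lemma,
\begin{equation}\label{Err}
\|w(t)\|+\|r(t)\|_X\le C(\delta+\eps)e^{-c\eps^2(t-T)},
\end{equation}
where $C,c$ do not depend on $\delta,T,\eps$. For $\delta$ and $\eps$ small, the smallness conditions are never violated, and $\fe$ is global.

The decay estimate follows from \eqref{Err}, from the decay of $n-\bar n$, and from Theorem \ref{ThFirst} on $[0,T]$. The quantity in \eqref{Unif} is $O(\eps)$ for $t\le T$, and at most $C(\delta+\eps)$ for $t\ge T$. We let $\eps$ and then $\delta$ tend to zero.
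\end{proof}

\subsection{Collisions between like particles}

Let $\beta=0$, so that $\cL=L$. The previous argument fails, because $Q(Pw,Pw)$ no longer vanishes and the dissipation controls only $\eps^2\|Pw\|$. We remove this term by a change of unknown.

Identify $U\in\cN$ with its coefficients $(a,b,e)$. Let $\mu_{b,e}$ be the Maxwellian of mass $1$, velocity $b$ and temperature $1+e$. For small $U$, define $N(U)$ by
\[
(1+a)\mu_{b,e}=\mu+U+N(U).
\]
The map $N$ vanishes to second order at $U=0$, and its derivatives in $U$ are $O(\mu^{3/4})$. It commutes with rotations, so $\cG N(U)=N'(U)\cG U$. Computing the moments gives
\begin{equation}\label{Mom}
\int N(U)\dd v=0,\qquad|PN(U)|\le C|U|\,|(b,e)| .
\end{equation}
We extend the definition of $\Pi$ to $\eps>0$ by $\Pi h=P\int_\T S^{-1}h\dd z$. Then $\Pi\cT_\eps=\eps^{-1}\cG\Pi$.

Given $F$ with $\|F-\mu\|$ small, let $U(\bar x)$ be the small solution of $U+PN(U)=\Pi(F-\mu)$. We set
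\begin{equation}\label{Change}
h=F-\mu-SN(U),\qquad g=h-SU,\qquad\cM=S\big[(1+a)\mu_{b,e}\big].
\end{equation}
Then $\Pi h=U$ and $F=\cM+g$, and $\|h\|$ is comparable to $\|F-\mu\|$. The function $\cM$ is a Maxwellian whose parameters are evaluated at the guiding center. Apply Lemma \ref{Obs} to $S^{-1}h=U+S^{-1}g$. Since $m=1$ for $\ell_3\ne0$, we obtain
\begin{equation}\label{DU}
\cD(U)+\|g\|_+\le C\cD(h).
\end{equation}
The next lemma shows that, in the new unknown, the nonlinear terms are controlled by the dissipation.

\begin{lemma}\label{Null}
Let $H=N'(U)(1+PN'(U))^{-1}\Pi Q(F,F)$. If $\|h\|$ is small, then, uniformly in $\eps$,
\[
\|Q(F,F)-Lh\|_-+\cD^*(SH)\le C\|h\|\,\cD(h).
\]
\end{lemma}

\begin{proof}
We have
\[
Q(F,F)-Lh=\big[Q(\cM,\cM)-LSU\big]+\tQ(\cM-\mu,g)+Q(g,g).
\]
The last two terms are estimated by \eqref{Bil} and \eqref{DU}.

For the bracket, write $(S-1)a=a_1+a_2$. Here $a_1$ is $\eps\,\pv\cdot\nabla a$ restricted to the modes with $\eps\jv\ell\le1$. For each $v$ we have
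\[
|a_1|_2\le C\jv v|ma|_2,\qquad|a_2|_2\le C\jv v^2|m^2a|_2,\qquad|(S-1)(b,e)|_2\le C\jv v|m(b,e)|_2 .
\]
We decompose
\begin{align*}
\cM&=(1+a)\mu_{b,e}+a_1\mu_{b,e}+\Psi,&\Psi&=a_2\mu_{b,e}+(1+Sa)(S-1)\mu_{b,e},\\
SU&=U+a_1\mu+\Psi_0,&\Psi_0&=a_2\mu+(S-1)(U-a\mu).
\end{align*}
The mean value formula in $(b,e)$ and the algebra property give
\[
\|\Psi\|_+\le C\cD(U),\qquad\|\Psi-\Psi_0\|_+\le C\|U\|\cD(U),\qquad\|a_1\mu_{b,e}\|_+\le C|ma|_2 .
\]
The function $a_1$ is linear in $v$, and hence is a collision invariant. Therefore $\tQ(\mu_{b,e},a_1\mu_{b,e})=0$ and $LSU=L\Psi_0$. The bracket is thus equal to
\[
L(\Psi-\Psi_0)+\tQ\big((1+a)\mu_{b,e}-\mu,\Psi\big)+Q\big(a_1\mu_{b,e}+\Psi,\ a_1\mu_{b,e}+\Psi\big).
\]
Since $|ma|_2^2\le|a|_2|m^2a|_2$, each term is bounded by $C\|U\|\cD(U)$. This proves the first estimate. With \eqref{Coer} it implies
\begin{equation}\label{QF}
\|Q(F,F)\|_-\le C\cD(h).
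\end{equation}

Next, $PQ(F,F)=0$, so $\Pi Q(F,F)=P\int(S^{-1}-1)Q(F,F)\dd z$. Hence $\|m^{-1}\Pi Q(F,F)\|\le C\cD(h)$. For functions of $\bar x$, the norm $|m^{-1}\psi|_2$ is equivalent to $\eps^{-1}\|\psi\|_{H^1}+\|\psi\|_{H^2}$, uniformly in $\eps$. Multiplication by an element of $H^2(\T^2)$ is bounded on both $H^1$ and $H^2$. Since $N'(0)=0$, we deduce
\[
\|m^{-1}H\|\le C\|U\|\cD(h).
\]
By \eqref{Mom}, $H$ has zero integral in $v$. When $H$ is tested against a function $h'$, the coefficient $a$ of $Ph'$ therefore does not contribute, and $(H,h')\le C\|m^{-1}H\|\cD(h')$. We conclude because $S$ is unitary and $S^{-1}$ is bounded for $\cD$.
\end{proof}

\begin{proof}[ (of Theorem \ref{ThPure})]
By Proposition \ref{RelaxX} and Theorem \ref{ThFirst}, there is $T$ such that, for $\eps$ small,
\[
\|\fe(T)-\mu\|_X\le\delta:=C\delta_0,
\]
with a universal constant $C$. We apply Lemma \ref{Red} with $F_T=\mu$, and define $h$ and $U$ by \eqref{Change}.

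Put $\dot U=(\partial_t+\eps^{-1}\cG)U$. Applying $\Pi$ to \eqref{EqF} gives
\[
(1+PN'(U))\dot U=\Pi\big(Q(F,F)+\cA r\big).
\]
On the other hand $(\partial_t+\cT_\eps)SN(U)=SN'(U)\dot U$. Therefore
\[
(\partial_t+\cT_\eps)h=Lh+\big[Q(F,F)-Lh-SH\big]+\Sigma_2,\qquad\|\Sigma_2\|\le C\|r\|_X,\qquad h(T)=0 .
\]
The total mass, energy and parallel momentum of $\fe$ are conserved, and its total perpendicular momentum rotates. By \eqref{Hyp} they all remain equal to those of $\mu$. Thus $\bar h=-\bar r-\int PN(U)\dd\bar x$. Using \eqref{Mom} and $m\ge\eps$, we find
\[
\eps\|\bar h\|\le C\|r\|_X+C\|h\|\cD(h).
\]
As long as $\|h\|$ is below a universal constant, Proposition \ref{Hypo} and Lemma \ref{Null} give
\[
\ddt\cE(h)+c\,\cD(h)^2\le C\delta e^{-\lambda(t-T)}(\|h\|+\delta).
\]
Since $\cD(h)\ge c\eps^2\|h\|$, it follows that
\[
\|h(t)\|\le C\delta e^{-c\eps^4(t-T)},\qquad\int_T^t\cD(h)^2\dd s\le C\delta^2,
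\]
with universal constants. If $\delta_0$ is small, the smallness conditions hold for all times. Hence $\fe$ is global, and the first inequality in \eqref{Four} is proved.

For the second one, consider the density of guiding centers $\rho^\eps=\iint S^{-1}\fe\dd v\dd z$. It differs from $\iint\fe\dd v\dd z$ by $O(\eps)$ in $L^2(\T^2)$, uniformly in time, and
\[
\partial_t\rho^\eps=\iint Q(\fe,\fe)(t,x-\eps\,\pv,v)\dd v\dd z .
\]
Expand the right hand side in $\eps$. The terms of order $0$ and $1$ vanish, by the conservation of mass and momentum. Hence $\|\partial_t\rho^\eps\|_{L^2}\le C\eps^2\|Q(\fe,\fe)\|_X$. The last norm is bounded on $[0,T]$. For $t\ge T$ it is at most $C(\cD(h)+\|r\|_{X_+})$, by \eqref{QF} and \eqref{Bil}. Integrating in time gives
\[
\|\rho^\eps(t)-\rho^\eps(0)\|_{L^2}\le C\eps^2(1+\sqrt t\,),
\]
which completes the proof.
\end{proof}

\appendix
\section{Proof of Proposition \ref{Local}}\label{App}

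Write $\D_V=\partial_t+V\cdot\nabla_x$. Suppose that $\D_Vh+\nu h=\Sigma$, with $\nu\ge0$ and $\jv v^k|\Sigma|\le\frac12\nu\,y(t)+\vartheta(t)$, where $y$ is nondecreasing. Integration along the characteristics gives
\begin{equation}\label{Max}
\|h(t)\|_{\infty,k}\le\|h(0)\|_{\infty,k}+\tfrac12y(t)+\int_0^t\vartheta\dd s .
\end{equation}

\emph{Part 3.} We have $\cC'(\bar f)h=Q^+(h,2\bar f+\beta\mu)-\nu[\bar f+\beta\mu]h-\bar f\nu[h]$. By \eqref{P1}, we can apply \eqref{Max} with $\nu=\nu[\bar f+\beta\mu]$, $y(t)=\sup_{s\le t}\|h(s)\|_{\infty,k}$ and $\vartheta=C_{k,K}\,y+\|\Sigma\|_{\infty,k}$. Gronwall's lemma gives the result. Uniqueness follows, since $\cC(f_1)-\cC(f_2)=\cC'(\frac{f_1+f_2}2)(f_1-f_2)$.

\emph{Part 2.} We have $\cI(\jv\cdot^2f)\le C\|f\|_{\infty,5}$. For $k\ge18$ and $F=f+\beta\mu$, the bounds \eqref{P1} and \eqref{P2} give
\begin{equation}\label{Tame}
\jv v^kQ^+(f,F)\le\|f\|_{\infty,k}\Big(\tfrac12\nu[F]+C_k\big(1+\cI(\jv\cdot^2f)\big)\Big).
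\end{equation}
By \eqref{Max}, all the norms $\|f\|_{\infty,k}$ are bounded on $[0,T)$.

The operator $Q$ obeys the Leibniz rule both in $x$ and in $v$. Thus $\partial_{x,v}^\alpha f$ solves the linearized equation, with two kinds of sources. The first consists of collision terms involving derivatives of $f$ of lower order, which are estimated by \eqref{P3}. The second consists of derivatives of the same order with fewer derivatives in $v$, multiplied by the bounded coefficients $\partial_vV$. We conclude by part 3 and induction. The extension beyond $T$ follows from part 1.

\emph{Part 1.} Let $f_0=\fin$ and $F_j=f_j+\beta\mu$, and define
\[
\D_Vf_{j+1}+\nu[F_j]f_{j+1}=Q^+(f_j,F_j),\qquad f_{j+1}(0)=\fin .
\]
The iterates are nonnegative and take values in $\mathscr S$. By \eqref{Max} and \eqref{Tame}, the quantities $y_j(t)=\sup_{s\le t}\|f_j(s)\|_{\infty,k}$ satisfy
\[
y_{j+1}(t)\le\|\fin\|_{\infty,k}+\tfrac12y_j(t)+C_k\int_0^t(1+\|f_j\|_{\infty,18})\,y_j\dd s .
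\]
For $k=18$ they are bounded on an interval $[0,t_*]$, where $t_*$ depends only on $\|\fin\|_{\infty,18}$. For larger $k$ the inequality is linear, so they are bounded on the same interval. The derivatives satisfy linear inequalities of the same form, by the argument of part 2.

Finally, $h_j=f_{j+1}-f_j$ solves
\[
\D_Vh_j+\nu[F_j]h_j=Q^+(h_{j-1},f_j+F_j)-Q^+(h_{j-1},h_{j-1})-f_j\nu[h_{j-1}].
\]
By \eqref{P2} we have $\|Q^+(h,h)\|_{\infty,18}\le C\|h\|_{\infty,19}\|h\|_{\infty,5}$. Then \eqref{P1} and \eqref{Max} give
\[
\sup_{s\le t}\|h_j\|_{\infty,18}\le\big(\tfrac12+Ct\big)\sup_{s\le t}\|h_{j-1}\|_{\infty,18}.
\]
The iterates converge on a short interval, and in $\mathscr S$ by interpolation. The limit is smooth in time by the equation.\hfill$\Box$

\end{document}
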